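\documentclass[10pt]{article}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[a4paper,margin=1in]{geometry}
\usepackage[colorlinks=true]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\E}{\mathbb E}
\renewcommand{\P}{\mathbb P}
\newcommand{\bP}{\mathbf P}
\newcommand{\bE}{\mathbf E}
\newcommand{\Ac}{\mathcal A}
\newcommand{\Bc}{\mathcal B}
\newcommand{\Cc}{\mathcal C}
\newcommand{\Fc}{\mathcal F}
\newcommand{\Gc}{\mathcal G}
\newcommand{\Lc}{\mathcal L}
\newcommand{\Oc}{\mathcal O}
\newcommand{\Tc}{\mathcal T}
\newcommand{\one}{\mathbf 1}
\newcommand{\eps}{\varepsilon}
\newcommand{\txi}{\tilde\xi}
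\newcommand{\br}[1]{\langle #1\rangle}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\Var}{Var}

\title{Limit laws for the thick points of 4D critical\\ branching Brownian motion and branching random walk}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Consider critical branching Brownian motion in $\R^4$ or critical branching random walk on $\Z^4$, conditioned to survive until time $R^2$. We prove that the maximal thickness of a site, centred and divided by $\log R$, converges in law to a randomly shifted Gumbel variable. The centring has a second-order term with a positive sign. For every $a\in(0,4)$ we also prove that the counting measure of the $a$-thick points, divided by $R^{4-a}(\log R)^{a-1}$, converges in law to a nonzero random measure. Berestycki, Hutchcroft and Jego had found the leading exponents for branching Brownian motion. For branching random walk, our results include their conjecture that there are $R^{4-a+o(1)}$ thick points for all $a<4$.
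\end{abstract}

\tableofcontents

\section{Introduction}

\subsection{Overview}

In this paper we obtain the scaling limit of the thick points, and the limit law of the maximal thickness, for critical branching particle systems in four dimensions. Four is the critical dimension for such a system to hit points, as two is for a single Brownian path.

The thick points of these systems were first studied by Berestycki, Hutchcroft and Jego. For branching Brownian motion conditioned to survive until time $R^2$, they proved that $R^{4-a+o(1)}$ unit balls receive at least $\frac a2(\log R)^2$ pioneers, and that the largest number of pioneers is $(2+o(1))(\log R)^2$ \cite[Theorem 1.5]{BHJ}. For the local times of branching random walk they proved the corresponding lower bounds. They obtained the upper bound only for $a$ below an unspecified constant $a_0$, and conjectured it for all $a<4$ \cite[Theorem 1.10]{BHJ}. They also asked for a limiting measure carried by the thick points. Our results, which hold for both models, are as follows.

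\begin{itemize}
\item Theorem \ref{T:max} gives the second-order term of the maximal thickness and shows that the fluctuations converge in law. For branching random walk, even the first-order term is new.
\item Theorem \ref{T:measure} replaces $R^{4-a+o(1)}$ by the exact normalisation $R^{4-a}(\log R)^{a-1}$ and constructs the limiting measure, for every $a\in(0,4)$.
\item Theorem \ref{T:tight} shows that these orders of magnitude are unchanged by killing on a macroscopic sphere. It contains the conjecture of \cite{BHJ}, for every critical offspring law with an exponential moment.
\end{itemize}

\subsection{Setup}

A \textbf{pioneer} of a closed set is a point of the genealogical tree that lies in the set while none of its ancestors does. We treat two models, each with a thickness $\ell_x$ and a constant $\kappa$.

\paragraph{Branching Brownian motion (BBM).} Particles move as standard Brownian motions in $\R^4$. At rate one, each is replaced by $0$ or $2$ particles with equal probability. We let $\ell_x$ be the number of pioneers of the unit ball centred at $x$, and set $\sigma^2=1$ and $\kappa=2$.

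\paragraph{Branching random walk (BRW).} This is simple random walk on $\Z^4$ indexed by a Bienaym\'e--Galton--Watson tree. The offspring law has mean one, variance $\sigma^2>0$ and a finite exponential moment. We let $\ell_x$ be the number of vertices located at $x$, and set $\kappa=\pi^2/(4\sigma^2)$.

\medskip
We write $\P_z$ for the law of the process started from one particle at $z$, and $\zeta$ for the extinction time of the tree. The set of $a$-thick points is
\[
\Tc_R(a)=\{x\in\Z^4:\kappa\ell_x\ge a(\log R)^2\}.
\]
For binary branching these are the two sets studied in \cite{BHJ}, since the constant called $m_1$ there equals $1/4$.

\subsection{The maximal thickness}

Define
\[
\mathsf M_R=\frac{\kappa}{\log R}\max_{x\in\Z^4}\ell_x-4\log R-2\log\log R .
\]

\begin{theorem}[Limit law of the maximum]\label{T:max}
For each of the two models there is a random variable $\mathcal Z$ with values in $(0,\infty)$ such that
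\[
\lim_{R\to\infty}\P_0(\mathsf M_R\le\alpha\mid\zeta>R^2)=\E\big[\exp(-e^{-\alpha}\mathcal Z)\big]\qquad\text{for every }\alpha\in\R .
\]
\end{theorem}

Thus the largest number of pioneers of BBM is $2(\log R)^2+\log R\log\log R$, up to fluctuations of order $\log R$. In particular $\Tc_R(4)$ is nonempty with high probability.

\paragraph{Context.} The typical thickness of a visited site is described in \cite{LGM,CL}, and its tail was estimated up to constants in the exponent in \cite{AHJ,AS}. For planar Brownian motion, the first order of the maximal thickness is due to Dembo, Peres, Rosen and Zeitouni \cite{DPRZ}. Rosen \cite{Rosen} proved tightness around a centring whose second-order term is negative. Limit laws are known for the most visited leaf of a regular tree \cite{BL} and for planar cover times \cite{LoSa,DRZ,Zhou}.

The positive sign in four dimensions has a simple heuristic explanation. By \cite[Theorem 6.1]{BHJ}, at a visited site $\kappa\ell_x$ resembles an exponential variable with mean $\log R+\log\log R$. The second term multiplies the probability of being $a$-thick by $(\log R)^a$. At $a=4$ this outweighs the factor $(\log R)^{-2}$ paid for hitting the site and for staying below a barrier.

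\subsection{The scaling limit of the thick points}

For $a\in(0,4)$ let
\[
\mu^a_R=\frac1{R^{4-a}(\log R)^{a-1}}\sum_{x\in\Tc_R(a)}\delta_{x/R}.
\]

\begin{theorem}[The measure of thick points]\label{T:measure}
For each of the two models and each $a\in(0,4)$, the measure $\mu_R^a$ under $\P_0(\,\cdot\mid\zeta>R^2)$ converges in law, for the weak topology, to a random measure on $\R^4$ that is almost surely finite and nonzero.
\end{theorem}

This limit is the four-dimensional counterpart of the Brownian multiplicative chaos of \cite{AHS,Jego20,Jego23}. On the way to Theorems \ref{T:max} and \ref{T:measure} we prove the following.

\begin{theorem}[Tightness, with or without killing]\label{T:tight}
Let $a\in(0,4)$ and $z_0\in\Z^4\cap B(0,R/2)$. Under $\P_{z_0}(\,\cdot\mid\zeta>R^2)$, both $\mathsf M_R$ and $\log\mu_R^a(\R^4)$ are tight as $R\to\infty$. This remains true if particles are killed on leaving $B(0,R)$, with $\zeta$ still the extinction time of the whole tree.
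\end{theorem}

\begin{remark}
The limits are obtained from the explicit macroscopic functionals \eqref{E:Phi}. We expect $\mathcal Z$ to be the mass of a critical version of the measure in Theorem \ref{T:measure}, but we do not prove this.
\end{remark}

\subsection{Structure of the paper}

\begin{itemize}
\item Section \ref{S:laplace} estimates $\E[e^{\lambda\ell_x}]$ at a single, nearly critical, value of $\lambda$. The method works directly on the lattice.
\item Section \ref{S:tilt} tilts the law by $e^{\lambda\ell_x}$. Under the tilted law, the conditional mean of $\ell_x$ given the pioneers of shrinking cubes is a martingale with nearly Brownian increments.
\item Section \ref{S:barrier} proves barrier estimates for this martingale.
\item Sections \ref{S:first} and \ref{S:second} contain the truncated first and second moments, and the proof of Theorem \ref{T:tight}.
\item Section \ref{S:sharp} turns the first moment bound into an asymptotic formula.
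\item Section \ref{S:conv} proves Theorems \ref{T:max} and \ref{T:measure}.
\end{itemize}

Several ideas are borrowed. From \cite{BHJ} we take the use of the semilinear equation for positive exponential moments, the logarithmic shift in its solutions, the restriction to non-backtracking trajectories, and the use of independent subtrees to raise a small probability. Barriers go back to Bramson \cite{Bramson}, and the separation of coarse and fine scales follows Bramson, Ding and Zeitouni \cite{BDZ}. Correcting a Brownian harmonic function to obtain a supermartingale is in the spirit of Denisov and Wachtel \cite{DW}. Section \ref{S:conv} adapts Berestycki's $L^2$ argument \cite{Ber} and the Chen--Stein method \cite{AGG}.

\section{The Laplace transform of the thickness}\label{S:laplace}

\subsection{Conventions and classical facts}

We use the following facts, which hold for both models.
\begin{itemize}
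\item[(F1)] $\P(\zeta>T)\sim2/(\sigma^2T)$. Given $\zeta>T$, the population at time $T$ divided by $T$ converges in law to an exponential variable \cite{AN}.
\item[(F2)] The $\P_0$-probability that some particle leaves $B(0,r)$ is at most $Cr^{-2}$ \cite{LS,SF}.
\item[(F3)] A nonnegative subharmonic function on a ball is, at the centre, at most $C$ times its average (for the lattice, use \cite[Lemma 1.7.4]{Lawler}). The law of the entrance point of one trajectory into a fixed cube, given that it enters, converges to the harmonic measure of the cube as the starting point tends to infinity \cite[Section 6.5]{LL}.
\end{itemize}

\noindent\textbf{Convention.} \emph{Unless stated otherwise, particles are killed on leaving $D=B(0,2R)$. Killed particles and their descendants count towards $\zeta$ and nothing else. We set $L=\log R+t_0$, where $t_0$ is a large constant. All statements are for large $R$.} We write $\br z=1+|z|$.

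\medskip
Let $f$ be the offspring generating function and $\Psi(u)=f(1+u)-1-u=\sigma^2u^2/2+O(u^3)$. For BRW, let $P$ be the transition operator, $\Ac=I-P$ and $\gamma=\pi^2/8$. The Green function is $G(z)=2\pi^{-2}|z|^{-2}+O(|z|^{-4})$ \cite[Theorem 4.3.1]{LL}. For BBM, let $P=I$, $\Ac=-\frac12\Delta$, $\gamma=1$ and $G(z)=|z|^{-2}$. In both cases
\[
\sigma^2\kappa=2\gamma .
\]

Fix $x\in B(0,3R/2)$; for BBM it need not be a lattice point. The \emph{target} is the site $x$ for BRW and the unit ball around $x$ for BBM. We write $G_x=G(\cdot-x)$, or just $G$ when $x$ is clear. Without killing, $G_x(z)$ is the mean of $\ell_x$ from a point $z$ off the target. Put
\[
w(z)=\E_z[e^{\lambda\ell_x}],\qquad u=w-1,\qquad h(z)=\E_z[\ell_xe^{\lambda\ell_x}].
\]
The branching property gives
\begin{equation}\label{E:pde}
\Ac u=\Psi(Pu)\ \text{ in $D$ off the target},\qquad u=0\ \text{ outside }D .
\end{equation}
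At the target, $\Ac u=\Psi(Pu)+(e^\lambda-1)f(1+Pu)$ for BRW, and $u=e^\lambda-1$ for BBM. Truncating the tree after finitely many generations and passing to the limit shows that $u$ is bounded by any nonnegative supersolution, and solves the problem when one exists. The same remark applies to the moment equations below.

\subsection{Sub- and supersolutions}

For a smooth function $\varphi$, let $\|\varphi\|_*$ be the supremum of $|\varphi''|+|\varphi'''|$ within a fixed distance of its argument. The next lemma lets us compute on the lattice as if it were rotationally invariant.

\begin{lemma}\label{L:level}
There is a function $t(z)=L-\log|z-x|+O(|z-x|^{-3/2})$ such that, off the target,
\begin{equation}\label{E:level}
\Ac[G\varphi(t)]=-\gamma G^2\big(\varphi'+\tfrac12\varphi''+O(|z-x|^{-1/2}\|\varphi\|_*)\big).
\end{equation}
For BRW, $t(x)-L$ is a constant, and at $x$ the left side equals $\varphi+c\varphi'+O(\|\varphi\|_*)$ for a constant $c\in\R$.
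\end{lemma}

\begin{proof}
For BBM take $t=L-\log|z-x|$; there is no error term. For BRW take $x=0$, and let $g(z)=2\pi^{-2}|z|^{-2}\log|z|$ with $g(0)=0$. By Taylor's formula, $\varrho=\gamma G^2-\Ac g$ is an even function of size $O(|z|^{-6}\log|z|)$ at infinity. Pairing $y$ with $-y$ in $\sum_y(G(z-y)-G(z))\varrho(y)$ gives
\[
\gamma\,G*G^2=g+G*\varrho=g+c_0G+O(|z|^{-7/2}),\qquad c_0=\textstyle\sum_y\varrho(y).
\]
So $t=L+c_0-\gamma(G*G^2)/G$ has the stated expansion. Let $e$ be a step of the walk and $\nabla t=t(z+e)-t(z)$. For $z\ne0$ we have $\nabla t=-z\cdot e/|z|^2+O(|z|^{-3/2})$, and
\[
\E[G(z+e)\nabla t]=\gamma G(z)^2,\qquad\E[G(z+e)(\nabla t)^2]=\gamma G(z)^2\big(1+O(|z|^{-1/2})\big).
\]
The first identity is exact by the definition of $t$. It remains to expand $\varphi$ in
\[
\Ac[G\varphi(t)](z)=\varphi(t(z))\one_{\{z=0\}}-\E\big[G(z+e)\big(\varphi(t(z+e))-\varphi(t(z))\big)\big].\qedhere
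\]
\end{proof}

\begin{proposition}\label{P:u}
If $t_0$ is large, there is a constant $c_*$ such that the following holds for
\[
\lambda=\frac\kappa{L+\log L+c_*}.
\]
We have $u\le CG/t$ and $h\le CL^2G/t^2$ on $D$. Wherever $t$ exceeds a large constant,
\begin{equation}\label{E:uh}
u=\frac{\kappa G}{t+\log t+O(t^{-1/2})},\qquad h=\frac{L^2G}{t^2}\Big(1+O\big(|t^{-9/10}-L^{-9/10}|+L^{-1}\big)\Big).
\end{equation}
\end{proposition}

We keep this value of $\lambda$ for the rest of the paper.

\begin{proof}
Take a small constant $\eps$, and then $t_0$ large. Note that $t\ge t_0-C$ on $D$ and its boundary. Let
\[
\mu(t)=t^{-1/2}-L^{-3/4}e^{\eps(t-L)},\qquad T_\pm=t+\log t\mp\mu(t),\qquad U_\pm=\kappa G/T_\pm .
\]
By \eqref{E:level} and $\sigma^2\kappa=2\gamma$, off the target $\Ac U_\pm-\Psi(PU_\pm)$ equals $\gamma\kappa G^2T_\pm^{-2}$ times
\begin{multline*}
T_\pm'+\tfrac12T_\pm''-\frac{(T_\pm')^2}{T_\pm}-1+O\big(e^{(t-L)/2}(t^{-1}+\|T_\pm\|_*)\big)\\
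=\pm|\mu'|(1+O(\eps))+O\big(t^{-2}\log t+t^{-1}e^{(t-L)/2}\big).
\end{multline*}
Since $|\mu'|=\frac12t^{-3/2}+\eps L^{-3/4}e^{\eps(t-L)}$, this has the sign $\pm$. At the target, the left side of the required condition minus the right side is $\kappa L^{-2}(c_*-c\pm\mu(L)+O(L^{-3/4}))$ for a constant $c$. We take $c_*=c$. As $\mu(L)\sim L^{-1/2}$, the function $U_+$ is a strict supersolution, so $u\le U_+$.

To respect the outer boundary condition, put $\underline U=U_--\kappa GE$ with $E=e^{\eps(2t_0-t)}$. This is negative where $t\le2t_0$, hence near and beyond $\partial D$. Where $\underline U>0$, the new term lowers $\Ac U_-$ by $\gamma\kappa G^2E(\eps+O(\eps^2))$ and changes $\Psi(PU_-)$ by $O(G^2E/t)$. So $\underline U$ is a subsolution there, including at the target. Let $\theta\in[0,1]$ be minimal with $\underline U\le(1-\theta)u+\theta U_+$. If $\theta>0$, the right side is a positive strict supersolution by convexity, and a subsolution cannot touch it from below. So $\theta=0$, which proves the claims about $u$.

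Define the linearised operator $\Lc v=\Ac v-\Psi'(Pu)Pv$. The bounds on $u$ give $\Psi'(Pu)=2\gamma G(1-\eta)/t$, where $\log t/(2t)\le\eta\le C\log t/t$. Hence, off the target,
\begin{equation}\label{E:lin}
\Lc[G\varphi(t)]=-\gamma G^2\Big(\varphi'+\frac{2(1-\eta)}t\varphi+O\big(\|\varphi\|_*+|\varphi'|/t\big)\Big).
\end{equation}
In particular $\Lc[Gt^{-2}]>0$, so $\Lc$ satisfies the comparison principle.

We have $\Lc h=0$ off the target. At the target, $\Ac h=1+O((1+Ph)/L)$ for BRW and $h=e^\lambda$ for BBM. Thus $(1+C/L)L^2Gt^{-2}$ is a supersolution. By \eqref{E:lin}, if the constant $t_1$ is large, then
\[
(1-C/L)L^2G\Big(t^{-2}\big(1-t^{-9/10}+L^{-9/10}\big)-e^{\eps(t_1-t)}\Big)_+
\]
is a subsolution. This proves the claims about $h$.
\end{proof}

\section{The tilted measure}\label{S:tilt}

\subsection{Scales and pioneers}

Choose integers $s_0>\dots>s_N$, each a multiple of the next, and set
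\[
k_i=L-\log s_i,\qquad j_i=k_i\wedge(L-k_i),\qquad\Delta_i=k_{i+1}-k_i .
\]
We require that $\Delta_i=j_i^{1/5}+O(1)$, and that $j_0$ and $j_N$ are bounded but exceed a large constant. We also require that, for each fixed $i$, $k_i$ converges and $s_{N-i}$ is eventually constant as $R\to\infty$. To arrange this, choose the ratios $s_i/s_{i+1}$ from both ends independently of $R$. Then absorb the mismatch by bounded changes to those $\Delta_i$ with $j_i\ge L/4$.

The cubes of \emph{generation} $i$ are the translates of $[0,s_i)^4$ by $s_i\Z^4$. We write $rQ$ for the closed cube concentric with $Q$ and $r$ times as wide. A \emph{chain} for $x$ is a nested sequence of cubes $Q_i$ of generation $i$ with $x\in3Q_i$. Except in Lemma \ref{L:barrier}, we use the cubes $Q_i(x)$ that contain $x$.

Let $\Pi_i$ be the set of pioneers of $B_i=5Q_i$. Let $\Fc_i$ be generated by the process with the strict descendants of $\Pi_i$ removed. We only use an index $i$ when the initial particles are at distance at least $s_i$ from $x$, so that $t=k_i+O(1)$ on $\Pi_i$.

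Let $\Q$ be the probability measure with density proportional to $e^{\lambda\ell_x}$. Given $\Fc_i$, the subtrees rooted at $\Pi_i$ are independent under both $\P$ and $\Q$. Define
\begin{gather*}
Z_i=\sum_{z\in\Pi_i}G_x(z),\qquad\tilde A_i=\frac{\kappa Z_i}{k_i^2},\qquad M_i=\E[e^{\lambda\ell_x}\mid\Fc_i]=\prod_{z\in\Pi_i}w(z),\\
A_\infty=\frac{\kappa\ell_x}{L^2},\qquad A_i=\E_\Q[A_\infty\mid\Fc_i]=\frac\kappa{L^2}\sum_{z\in\Pi_i}\frac{h(z)}{w(z)} .
\end{gather*}
So $A_i$ is a $\Q$-martingale, and $\tilde A_i$ is an explicit substitute for it. By \eqref{E:uh},
\begin{equation}\label{E:MA}
\log M_i=\tilde A_i\big(k_i-\log k_i+O(1)\big),\qquad A_i=\tilde A_i\big(1+O(j_i^{1/10}/k_i)\big).
\end{equation}

\begin{lemma}\label{L:moments}
Let $i<m\le N$ with $\Delta:=k_m-k_i\le k_i$. For integers $2\le p\le400$,
\begin{align}
\E_\Q[(A_m-A_i)^2\mid\Fc_i]&=2A_i\big(k_i^{-1}-k_m^{-1}\big)\big(1+O(\Delta^{-1}+k_i^{-9/10})\big),\label{E:var}\\
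\E_\Q[|A_m-A_i|^p\mid\Fc_i]&\le C\big((1+A_i)\Delta/k_i^2\big)^{p/2}.\label{E:pmom}
\end{align}
The second bound also holds for $m=\infty$, with $k_\infty=L$.
\end{lemma}

\begin{proof}
Let $v_p(z)=\E_z[e^{\lambda\ell_x}A_m^p]$, so that $v_1=\kappa h/L^2$. In $D\setminus B_m$ the branching property gives
\begin{equation}\label{E:vp}
\Lc v_p=\sum_\pi\Psi^{(|\pi|)}(Pu)\prod_{b\in\pi}Pv_{|b|},
\end{equation}
where $\pi$ runs over the partitions of $\{1,\dots,p\}$ with at least two blocks. Let $\varphi(t)=k_mt^{-3}e^{(k_m-t)/\Delta}$. Since $t_0$ and $\Delta$ are large, \eqref{E:lin} gives
\[
\Lc[G\varphi^p]\ge\gamma G^2\varphi^p/(2\Delta).
\]
We claim that $v_p\le CG\varphi^p\Delta^{p-1}$. This holds for $p=1$, and for all $p$ on the boundary of $D\setminus B_m$. If it holds below $p$, the right side of \eqref{E:vp} is at most $CG^2\varphi^p\Delta^{p-2}$, and comparison gives the claim for $p$.

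For $m=\infty$ the target replaces $B_m$. For BRW there is then an extra source $O(L^{-2p}\Delta^{p-2})$ at $x$, which is covered because $\Ac[G\varphi^p](x)\ge cL^{-2p}$. In all cases,
\begin{equation}\label{E:single}
v_p\le CGk_i^{-2}(\Delta/k_i^2)^{p-1}\qquad\text{on }\Pi_i .
\end{equation}
Rosenthal's inequality for sums of independent variables now gives \eqref{E:pmom}.

For \eqref{E:var}, let $\hat v=2\kappa Gt^{-2}(t^{-1}-k_m^{-1})$. By \eqref{E:uh}, \eqref{E:lin} and \eqref{E:vp}, both $\Lc v_2$ and $\Lc\hat v$ equal $2\gamma\kappa G^2t^{-4}(1+O(t^{-9/10}))$. So $|\Lc(v_2-\hat v)|\le Ck_m^{-9/10}G^2\varphi^2$. On the boundary, $|v_2-\hat v|\le CG\varphi^2$. Comparison gives
\[
|v_2-\hat v|\le CG\varphi^2\big(1+\Delta k_m^{-9/10}\big).
\]
The variance contributed by a pioneer is $v_2/w-(v_1/w)^2=\hat v\,(1+O(\Delta^{-1}+k_i^{-9/10}))$. Summing over $\Pi_i$ gives \eqref{E:var}.
\end{proof}

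\subsection{Good events}

We treat two regimes at once, indexed by $\nu\in\{1,2\}$. The thickness parameter $a$ may now depend on $R$:
\[
\nu=1:\quad a\to a_\infty\in(0,4),\qquad\qquad\nu=2:\quad a=4+\frac{2\log L+O(1)}L,\quad a_\infty=4 .
\]
Constants may depend on $a_\infty$ and on the bound in this $O(1)$. A site is \emph{thick} if $\ell_x\ge n:=aL^2/\kappa$. Put
\[
q=L^{-\nu}e^{-\lambda n}\asymp L^{a-\nu}R^{-a},
\]
so that $qR^4\asymp1$ when $\nu=2$. Define
\[
V_i=2a\Big(\frac1{k_i}-\frac1L\Big),\quad\delta_i=1-\frac{V_{i+1}}{V_i},\quad Y_i=a-A_i,\quad\xi_i=\frac{Y_i}{\sqrt{V_i}},\quad\txi_i=\frac{a-\tilde A_i}{\sqrt{V_i}} .
\]
Then $V_i\asymp j_i/k_i^2$ and $\Delta_i/(2j_i)\le\delta_i\le2\Delta_i/j_i$. By \eqref{E:MA}, $|\xi_i-\txi_i|\le C\tilde A_ij_i^{-2/5}$. Let
\[
I_i=[-j_i^{1/10},j_i^{1/10}]\quad(\nu=1),\qquad\qquad I_i=[j_i^{-1/10},j_i^{1/10}]\quad(\nu=2).
\]
Let $\epsilon_i$ stand for $e^{-ck_i}$ if $\nu=1$ and for $\exp(-cj_i^{2/5})$ if $\nu=2$, where $c>0$ may decrease from line to line. If $\txi_i\in I_i$, then \eqref{E:MA} gives
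\begin{equation}\label{E:Mbound}
M_i\le Ce^{4k_i}\epsilon_i,\qquad\text{and for $\nu=2$ also}\qquad M_i\le Ce^{a(k_i-\log k_i)}\epsilon_i .
\end{equation}

Let $i^*$ be the last index with $L-k_i\ge L^{1/10}$, and for $i\ge4$ let $\hat B_i=B_{(i\wedge i^*)-4}$. There is \emph{backtracking at step $i$} if a descendant of $\Pi_i$ leaves $\hat B_i$ before its ancestral line reaches $B_{i+1}$. The good event is
\[
\Gc_{i,m}=\{\txi_l\in I_l\text{ for }i\le l\le m,\text{ and no backtracking at steps }i,\dots,m-1\}.
\]
An event of $\Fc_{i+1}$ is \emph{rare at step $i$} if its $\Q(\,\cdot\mid\Fc_i)$-probability is $O(j_i^{-10})$ whenever $\txi_i\in I_i$.

\begin{lemma}\label{L:rare}
Let $E\in\Fc_{i+1}$. If $\P(E\mid\Fc_i)\le Ce^{-6\Delta_i}$ whenever $\txi_i\in I_i$, then $E$ is rare. In particular, backtracking is rare.
\end{lemma}

\begin{proof}
Let $\txi_i\in I_i$, so that $A_i\le9/2$. By \eqref{E:pmom}, the event $k_i|A_{i+1}-A_i|>\Delta_i/4$ is rare. Off this event, \eqref{E:MA} gives $M_{i+1}/M_i\le e^{5\Delta_i}$. This ratio is the conditional density of $\Q$ on $\Fc_{i+1}$, which proves the first claim.

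There are at most $Ck_i^2s_i^2$ pioneers. By (F2), the conditional $\P$-probability that any of their descendants ever leaves $\hat B_i$ is at most
\begin{equation}\label{E:leave}
Ck_i^2\big(s_i/s_{(i\wedge i^*)-4}\big)^2\le e^{-6\Delta_i}.
\end{equation}
Here we used that $k_i\le j_i^{10}$ for $i\le i^*$.
\end{proof}

\section{Barrier estimates}\label{S:barrier}

Let
\[
\phi(\xi)=\xi^{\nu-1}e^{-\xi^2/2},\qquad\psi(\xi)=(1+\xi^2)^{-2},\qquad K_i=V_i^{-\nu/2}\psi(\xi_i).
\]
With $\xi=Y/\sqrt V$, the function $V^{-\nu/2}\phi(\xi)$ solves the heat equation $\partial_VF=\frac12\partial_Y^2F$. For $\nu=2$ it vanishes at $Y=0$. It would give a martingale if $Y$ were Brownian. We correct it by a small multiple of $K_i$.

\begin{lemma}\label{L:step}
Suppose that, for $V\in[V_{i+1},V_i]$ and $b+d\le3$,
\begin{equation}\label{E:class}
|\partial_V^b\partial_Y^dF(V,Y)|\le CV^{-\nu/2-b-d/2}\br\xi^{-4-d}.
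\end{equation}
Then, with the right side evaluated at $(V_i,Y_i)$,
\[
\E_\Q[F(V_{i+1},Y_{i+1})\mid\Fc_i]=F+\delta_iV_i\big(\tfrac12\partial_Y^2F-\partial_VF\big)+O(\delta_ij_i^{-1/5}K_i).
\]
\end{lemma}

\begin{proof}
Drop the index $i$ and let $\chi=(Y_{i+1}-Y_i)/\sqrt{V_i}$. Since $A_i/a=1+O(j^{-1/2}|\xi|)$, Lemma \ref{L:moments} gives the conditional moments
\begin{equation}\label{E:chi}
\E_\Q\chi=0,\qquad\E_\Q\chi^2=\delta\big(1+O(j^{-1/5}\br\xi)\big),\qquad\E_\Q|\chi|^p\le C(\delta\br\xi)^{p/2}.
\end{equation}
Expand $F$ to first order in $V$ and second order in $Y$. If $|\chi|\le\br\xi/2$, the remainder is at most
\[
CV^{-\nu/2}\big(|\chi|^3\br\xi^{-7}+\delta|\chi|\br\xi^{-5}+\delta^2\br\xi^{-4}\big).
\]
Otherwise it is at most $CV^{-\nu/2}\chi^2\le CV^{-\nu/2}\chi^{16}\br\xi^{-14}$. Both bounds have mean $O(\delta^{3/2}K)$, and $\delta^{1/2}\asymp j^{-2/5}$.
\end{proof}

For $\nu=2$, let $\Bc_{i,m}$ be the event that $\xi_l\ge-2j_l^{-1/10}$ for $i\le l\le m$. For $\nu=1$, let it be the sure event. In both cases $\Gc_{i,m}\subset\Bc_{i,m}$. Set
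\[
H_i^\theta=V_i^{-\nu/2}\phi(\xi_i)_++j_i^{-\theta}K_i,\qquad H_i=H_i^{1/1000},\qquad H_i'=H_i^{1/20}.
\]
Note that $H_i'\le H_i\le CV_i^{-\nu/2}\le Ck_i^2$.

\begin{proposition}\label{P:super}
For $\theta\in\{1/1000,1/20\}$ and every stopping time $\tau\in[i,N]$,
\[
\E_\Q\Big[H^\theta_\tau\one_{\Bc_{i,\tau}}+\sum_{l=i}^{\tau-1}\delta_lj_l^{-\theta}K_l\one_{\Bc_{i,l}}\Bigm|\Fc_i\Big]\le CH_i^\theta .
\]
\end{proposition}

\begin{proof}
Applying $V(\frac12\partial_Y^2-\partial_V)$ to $V^{-\nu/2}\psi(\xi)$ gives $V^{-\nu/2}$ times
\[
\tfrac12(\psi''+\xi\psi'+\nu\psi)=\Big(\frac\nu2-2+\frac{12\xi^2}{(1+\xi^2)^2}\Big)\psi .
\]
This is at most $-\psi/2$ if $|\xi|\le1/5$ or $|\xi|\ge5$. So it is at most $-\psi/2+C_1\phi_+$, for all $\xi$ if $\nu=1$ and for $\xi\ge-1/5$ if $\nu=2$. Let
\[
\eta_i=j_i^{-\theta},\qquad c_i=1+2C_1\sum_{l=i}^{N-1}\delta_l\eta_l,\qquad\hat H_i=c_iV_i^{-\nu/2}\phi(\xi_i)+\eta_iK_i .
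\]
As $j_0$ and $j_N$ are large, we have $c_i\le2$ and $|\eta_{i+1}/\eta_i-1|\le3\theta\delta_i$. As $\theta<1/10$, we have $\hat H_i\asymp H_i^\theta$ on $\Bc_{i,i}$. On this event Lemma \ref{L:step} gives
\[
\E_\Q[\hat H_{i+1}\mid\Fc_i]\le\hat H_i-\tfrac3{10}\delta_i\eta_iK_i,
\]
because the decrease of $c_i$ absorbs the term $C_1\phi_+$.

The variable $\hat H_{i+1}$ is negative only if $\nu=2$ and $\xi_{i+1}\le-\eta_i/4$. On $\Bc_{i,i}$ this forces $|\chi|\ge c\eta_i\br{\xi_i}$. By \eqref{E:chi}, this has probability at most $Cj_i^{-10}\psi(\xi_i)$. Hence, on $\Bc_{i,i}$,
\[
\E_\Q[\hat H_{i+1}\one_{\Bc_{i+1,i+1}}\mid\Fc_i]\le\hat H_i-\tfrac14\delta_i\eta_iK_i .
\]
Optional stopping concludes the proof.
\end{proof}

We record how this is used to discard errors. Let $\mathcal R_l$ be rare at step $l$ and contained in $\{\txi_l\in I_l\}$. Then $V_{l+1}^{-\nu/2}\Q(\mathcal R_l\mid\Fc_l)\le C\delta_lj_l^{-8}K_l$. Suppose that $j_\tau\ge j$, and let $l\ge i$ range over indices with $j_l\ge j$. Proposition \ref{P:super} with $\theta=1/1000$ gives
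\begin{equation}\label{E:errors}
\E_\Q\Big[j_\tau^{-1/400}K_\tau\one_{\Bc_{i,\tau}}+\sum_l\big(\delta_lj_l^{-1/400}K_l+V_{l+1}^{-\nu/2}\one_{\mathcal R_l}\big)\one_{\Bc_{i,l}}\Bigm|\Fc_i\Big]\le Cj^{-1/1000}H_i .
\end{equation}

\begin{lemma}\label{L:ballot}
\begin{enumerate}
\item[(a)] Let $i<m$. Let $F$ solve the heat equation for $V\ge V_m$, with $|F|\le CV^{-\nu/2}|\phi(\xi)|$. Suppose that $j_l^{-1/20}F$ satisfies \eqref{E:class} at each step $l\in[i,m)$. If $\txi_i\in I_i$, then
\[
\E_\Q[F(V_m,Y_m);\Gc_{i,m}\mid\Fc_i]=F(V_i,Y_i)+O\big((j_i\wedge j_m)^{-1/1000}H_i\big).
\]
\item[(b)] If $i\le i_1\le i_2\le m$, then $\E_\Q[H'_m;\Bc_{i,m}\setminus\Gc_{i_1,i_2}\mid\Fc_i]\le C(j_{i_1}\wedge j_{i_2})^{-1/1000}H_i$.
\item[(c)] If $k_m\ge L/2$, then $L^\nu\E_\Q[e^{-\lambda(\ell_x-n)/2};\ell_x\ge n\mid\Fc_m]\le C(j_m)H_m'$.
\end{enumerate}
\end{lemma}

\begin{proof}
The definition of $I_l$ implies that
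\begin{equation}\label{E:exit}
|\phi(\xi_l)|\le Cj_l^{-1/10}\psi(\xi_l)\qquad\text{on }\Bc_{l,l}\cap\{\txi_l\notin I_l\}.
\end{equation}

(a) Let $\tau$ be the first index at which $\Gc_{i,\tau}$ fails. By Lemma \ref{L:step}, the conditional mean of $F(V_{\tau\wedge m},Y_{\tau\wedge m})$ is $F(V_i,Y_i)$, up to errors $O(\delta_lj_l^{-3/20}K_l)$ at the steps $l<\tau\wedge m$. It remains to bound the contribution of $\{\tau\le m\}$. Backtracking is rare, and so is $|\xi_{l+1}-\xi_l|>j_l^{-1/10}$, by \eqref{E:chi}. If neither occurs at step $\tau-1$, then $\Bc_{i,\tau}$ holds and $|F(V_\tau,Y_\tau)|\le Cj_\tau^{-1/10}K_\tau$ by \eqref{E:exit}. All these errors are covered by \eqref{E:errors}.

(b) Let $\tau$ be the first index at which $\Gc_{i_1,\tau}$ fails. By Proposition \ref{P:super}, the left side is at most $C\E_\Q[H'_\tau;\Bc_{i,\tau},\tau\le i_2\mid\Fc_i]$. Either there is backtracking at step $\tau-1$, or $H'_\tau\le Cj_\tau^{-1/20}K_\tau$ by \eqref{E:exit}. Apply \eqref{E:errors}.

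(c) The integrand is at most $C\psi((a-A_\infty)/\sqrt{V_m})$. By \eqref{E:pmom}, its conditional mean is at most $C\psi(\xi_m)$. Finally, $L^2\asymp j_m/V_m$.
\end{proof}

\section{Truncated first moment}\label{S:first}

We start from one particle at the origin and write $\bP=R^2\P_0$ and $\bE=R^2\E_0$. If $\dist(0,B_i)\ge s_i$, then Proposition \ref{P:u} and (F2) give
\begin{equation}\label{E:start}
\E_0[M_i;\Pi_i\ne\emptyset]= u(0)+\P_0(\Pi_i\ne\emptyset)\le C\br x^{-2}.
\end{equation}
Let $J$ be large. Let $i(x)$ be the first index with $k_i\ge J$ and $\dist(0,B_i)\ge s_i$. Then $k_{i(x)}\le CJ\log(5R/\br x)$, so
\begin{equation}\label{E:omega}
k_{i(x)}^2\,\Q(\Pi_{i(x)}\ne\emptyset)\le CJ^2\omega(x),\qquad\omega(x):=\br x^{-2}\log^2(5R/\br x).
\end{equation}
The left side dominates $c\,\E_\Q[H_{i(x)};\Pi_{i(x)}\ne\emptyset]$. By H\"older's inequality, the sum of $\omega$ over any $\eta R^4$ sites of $D$ is at most $C\eta^{1/4}R^2$.

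For $\nu=2$, call a cube $Q$ of generation $m$ \emph{eligible} if $j_m\ge J$, $Q$ meets $B(0,R)$, and $\dist(0,5Q)\ge s_m$. Let $\txi_Q(y)$ be the value of $\txi_m$ for the cube $Q$ and the target $y$. Define
\[
\Oc_J=\{\txi_Q(y)\ge-j_m^{-1/10}\text{ for every $m$, every eligible $Q$ of generation $m$, and every }y\in2Q\}.
\]
For $\nu=1$, let $\Oc_J$ be the sure event.

\begin{lemma}\label{L:barrier}
We have $\lim_{J\to\infty}\limsup_{R\to\infty}\bP(\Oc_J^c)=0$.
\end{lemma}

\begin{proof}
Let $\nu=2$. If $\Oc_J$ fails, take an offending cube $Q$ of least generation $m$, and write $k=k_m$ and $j=j_m$. The function $\txi_Q$ is harmonic on $4Q$. So $\Gamma(y)=(-2j^{1/10}\txi_Q(y)-1)_+$ is subharmonic there, and it exceeds $1$ somewhere in $2Q$. By (F3), its average over $3Q$ is at least $c$. For $y\in3Q$, the ancestors of $Q$ form a chain, and $\Bc_{i(y),m-1}$ holds for this chain by the minimality of $m$.

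Now fix $Q$ and $y$. By \eqref{E:MA},
\[
M_m^{-1}\Gamma(y)\le Ce^{-a(k-\log k)}\epsilon_m\one_{\{\txi_m<0\}}.
\]
By \eqref{E:chi}, on $\Bc_{m-1,m-1}$ we have $\Q(\txi_m<0\mid\Fc_{m-1})\le C\psi(\xi_{m-1})\le Cj^2k^{-2}H_{m-1}$. Proposition \ref{P:super} and \eqref{E:omega} therefore give
\[
\E_0[\Gamma(y);\Bc_{i(y),m-1}]\le CJ^2\omega(y)\,k^{-2}e^{-a(k-\log k)}\epsilon_m .
\]
If $i(y)=m$, this follows from \eqref{E:omega} alone. Averaging over $y$ and summing over $Q$,
\[
\bP(\Oc_J^c)\le CJ^2\sum_{m:\,j_m\ge J}k_m^{-2}e^{4k_m-a(k_m-\log k_m)}\epsilon_m .
\]
The choice of $a$ gives $k^{-2}e^{4k-a(k-\log k)}\le Ck^2L^{-2k/L}\le Cj^2$, and the lemma follows.
\end{proof}

Take $J_1\ge J_2\ge J$. Let $i_1$ be the first index with $k_i\ge J_1$, and $i_2$ the last with $L-k_i\ge J_2$. Let $\Lambda$ be the set of $x\in\Z^4\cap B(0,R)$ such that $\dist(0,B_{i_1}(x))\ge s_{i_1}$ and
\begin{equation}\label{E:cantor}
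B_{m+1}(x)\text{ lies in the interior of }Q_m(x)\qquad\text{for }i_1\le m<i_2 .
\end{equation}
The condition with index $m$ excludes a fraction $O(e^{-\Delta_m})$ of the sites. For $x\in\Lambda$, define
\[
E_x=\Gc_{i_1,i_2}\cap\{\ell_x\ge n\}\cap\{\text{no descendant of $\Pi_{i_2}$ leaves }\hat B_{i_2}\}.
\]
The sets $\hat B_l$ decrease, so
\begin{equation}\label{E:confined}
\text{on $E_x$, the descendants of $\Pi_l$ stay in $\hat B_l$, for each }l\in[i_1,i_2].
\end{equation}

\begin{proposition}\label{P:first}
Let $\Tc$ be the set of thick sites in $B(0,R)$. For $\alpha\ge0$,
\begin{align}
\bE[\#\{x\in\Tc:\kappa\ell_x\ge\kappa n+\alpha L\};\Oc_J]&\le C(J)e^{-\alpha/3}qR^4,\label{E:first1}\\
\bE[\#\{x\in\Tc:x\notin\Lambda\text{ or $E_x$ fails}\};\Oc_J]&\le C(J)J_2^{-1/1000}qR^4.\label{E:first2}
\end{align}
\end{proposition}

\begin{proof}
Let $m$ be the last index with $j_m\ge J$. We have $i(x)\le m$ for all but boundedly many $x$. The exceptions contribute $O(R^2e^{-\lambda n})=o(qR^4)$ by Markov's inequality. For the other sites, $\Oc_J\subset\Bc_{i(x),m}$. Write $\P_0(\cdot)=w(0)\E_\Q[e^{-\lambda\ell_x};\,\cdot\,]$. Lemma \ref{L:ballot}(c), Proposition \ref{P:super} and \eqref{E:omega} give
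\[
\P_0(\kappa\ell_x\ge\kappa n+\alpha L,\ \Oc_J)\le C(J)e^{-\alpha/3}q\,\omega(x).
\]
Summing gives \eqref{E:first1}, and also bounds the contribution of the sites $x\notin\Lambda$ to \eqref{E:first2}.

For $x\in\Lambda$, Lemma \ref{L:ballot}(b) supplies an extra factor $J_2^{-1/1000}$ when $\Gc_{i_1,i_2}$ fails. On $\Gc_{i_1,i_2}$ we have $M_{i_2}\asymp e^{\lambda n}$ and $H_{i_2}\asymp L^\nu$, with constants depending on $J_2$. Hence $\bP(\Gc_{i_1,i_2})\le C(J_1,J_2)q$. Given this event, the last condition in $E_x$ fails with probability $o(1)$, by (F2).
\end{proof}

\section{Truncated second moment (proof of Theorem \ref{T:tight})}\label{S:second}

In this section constants may depend on $J_1$ and $J_2$. Let $E_x^l$ be the event $E_x$ with $\Gc_{l,i_2}$ in place of $\Gc_{i_1,i_2}$. It depends only on $\Pi_l$ and its descendants. By Lemma \ref{L:ballot}(c) and Proposition \ref{P:super},
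\begin{equation}\label{E:onepoint}
\P(E^l_x\mid\Fc_l)\le C(J_2)\,qM_lH'_l\one_{\{\txi_l\in I_l\}}\le Cqk_l^2M_l\one_{\{\txi_l\in I_l\}}.
\end{equation}
In particular $\bP(E_x)\le Cq$, by \eqref{E:start}.

\subsection{The two-point estimate}

For $x\in\Lambda$ and $i_1\le m<i_2$, let $\Lambda_m(x)$ be the set of $y\in\Lambda$ for which $m$ is the first index $\ge i_1$ with $Q_m(y)\ne Q_m(x)$. These sets cover $\Lambda$, apart from the boundedly many sites of $Q_{i_2-1}(x)$.

\begin{proposition}\label{P:two}
We have $\sum_{y\in\Lambda_m(x)}\bP(E_x\cap E_y)\le Cq^2R^4\epsilon_m$.
\end{proposition}

\begin{proof}
There are at most $Cs_{m-1}^4$ sites $y$ in the sum.

\medskip\noindent\textbf{Distant pairs: $l:=m+5\le i^*$.} By \eqref{E:cantor}, the cubes $\hat B_l(x)$ and $\hat B_l(y)$ are disjoint. Stop the particles when they enter $B_l(x)\cup B_l(y)$, and let $\Pi^x$ and $\Pi^y$ be the two resulting families. By \eqref{E:confined}, on $E_x\cap E_y$ they equal $\Pi_l(x)$ and $\Pi_l(y)$. Their subtrees are conditionally independent, so we may apply \eqref{E:onepoint} to each family.

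For $\Pi^y$ we then use \eqref{E:Mbound}. For $\Pi^x$ we use \eqref{E:start}, which applies because $\Pi^x\subset\Pi_l(x)$ and $w\ge1$. This gives
\[
\bP(E_x\cap E_y)\le Cq^2k_l^4e^{4k_l}\epsilon_l .
\]
Now $s_{m-1}^4e^{4k_l}\le CR^4\exp(Cj_l^{1/5})$ and $k_l\le j_l^{10}$. These losses are absorbed by $\epsilon_l$.

\medskip\noindent\textbf{Close pairs: $m+5>i^*$.} Now let $l=m-1$ and $j=j_l\le CL^{1/10}$. If $\nu=1$, the bound $\bP(E_x)\le Cq$ suffices, since $qR^4\ge R^c$.

Let $\nu=2$. The two sites have the same pioneers $\Pi_l$, and $|x-y|\ge s_{m+1}$ by \eqref{E:cantor}. Put $S=G_x+G_y$ and
\[
U=(\lambda+C\lambda^2)S+\tfrac12\sigma^2(1+L^{-1/2})\lambda^2\,\Ac^{-1}(S^2).
\]
Here $\Ac^{-1}$ is the Green operator of the whole space, and for BBM the source $S^2$ is set to zero in the two targets. We have $\Ac^{-1}(G_x^2)=\gamma^{-1}G_x\,(\log\br{z-x}+O(1))$. So $U=\lambda S(1+O(L^{-9/10}))$ on $\hat B_l$, and therefore $\Ac U\ge\Psi(PU)$ there, off the targets.

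For large $C$, the conditions at the targets hold as well. For BRW the extra source at each target is $\lambda+O(\lambda^2)$. For BBM the boundary value on the sphere around $x$ is at most $e^\lambda\E_z[e^{\lambda\ell_y}]-1\le\lambda S+O(\lambda^2)$, and similarly around $y$. Hence $\E_z[e^{\lambda(\ell_x+\ell_y)}]\le1+U(z)$ for the process killed outside $\hat B_l$.

On $\Pi_l$ we have $\Ac^{-1}(G_xG_y)\le CG_x\log(2+s_l/|x-y|)\le Cj^{1/5}G_x$. So, on $\Pi_l$,
\[
U\le S\big(\lambda+\lambda^2j/\kappa+C\lambda^2j^{1/5}\big),\qquad\text{while}\qquad\log w\ge G_x\big(\lambda+\lambda^2j/\kappa-C\lambda^2\big)
\]
by \eqref{E:uh}. On the good events $\lambda^2Z_l\le C$ for both sites. By \eqref{E:confined} and Markov's inequality,
\[
\P(E_x\cap E_y\mid\Fc_l)\le e^{-2\lambda n+Cj^{1/5}}M_l(x)M_l(y)\,\one_{\Gc_{i_1,l}(x)}\one_{\{\txi_l(y)\in I_l\}} .
\]
By \eqref{E:Mbound}, $e^{-\lambda n}M_l(y)\le Ce^{-4j}\epsilon_l$. On $\Gc_{i_1,l}$ we have $H_l\ge cL^2/j^2$, so Proposition \ref{P:super} and \eqref{E:start} give $\bE[M_l(x);\Gc_{i_1,l}(x)]\le Cj^2L^{-2}$. Thus $\bP(E_x\cap E_y)\le Cqs_l^{-4}\epsilon_l$. This suffices because $qR^4\asymp1$.
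\end{proof}

\subsection{Lower bound and tightness}

\begin{proposition}\label{P:lower}
There is $c>0$ with the following property. Let $S$ be any set of at most $R^3$ sites, and start from one particle within distance $1$ of the origin. With probability at least $cR^{-2}$, there are at least $cqR^4$ thick sites outside $S$.
\end{proposition}

\begin{proof}
Fix $J_1=J_2$ large, and write $s=s_{i_1}$ and $k=k_{i_1}$. Let $Q$ be a cube of generation $i_1$ at distance about $10s$ from the origin. Let $Q'$ be the cube of the next generation that contains its centre.

A single trajectory stays in $D\setminus2Q$ until time $s^2$ and ends in $4Q\setminus3Q$ with probability at least some $p>0$. Given the tree, a fraction $p/2$ of the particles alive at time $s^2$ therefore do so, with probability at least $p/2$. By (F1), for any fixed $C$ there are at least $Ck^2s^2$ such particles with probability at least $cR^{-2}$.

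Each of them contributes an amount of order $s^{-2}$ to $\sum_zG_x(z)$. This sum varies by a factor $1+O(e^{-\Delta_{i_1}})$ as $x$ ranges over $Q'$. So we can select a subfamily $\Pi$ such that, for the process started from $\Pi$, we have $\txi_{i_1}\in[1,2]$ for every $x\in Q'$. Discarding the other particles can only reduce $\ell_x$ for $x\in Q'$.

Write $\P_\Pi$ for the law of this process, and let $x\in\Lambda\cap Q'$. As $J_1$ is large, Lemma \ref{L:ballot}(a) with $F=V^{-\nu/2}\phi(\xi)$ gives $\Q(\Gc_{i_1,i_2})\ge cL^{-\nu}$. Hence $\P_\Pi(\Gc_{i_1,i_2})\ge cq$. On this event and given $\Fc_{i_2}$, the variable $\ell_x$ has mean $n+O(L)$. It is a sum of order $L^2$ independent terms, with variances bounded below and, by \eqref{E:single}, bounded third moments. The central limit theorem and (F2) give $\P_\Pi(E_x)\ge cq$.

The proof of Proposition \ref{P:two} applies with $\P_\Pi$ in place of $\bP$, with $\E_\Pi M_l=M_{i_1}\le C$ replacing \eqref{E:start}. So the number of $x\in(\Lambda\cap Q')\setminus S$ for which $E_x$ holds has mean at least $cqR^4$ and second moment at most $C(qR^4)^2$. The Paley--Zygmund inequality concludes the proof.
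\end{proof}

\begin{proof}[Proof of Theorem \ref{T:tight}]
For the upper bounds we may assume that $z_0=0$ and that there is no killing. By (F1) and (F2), given $\zeta>R^2$ the process stays in $B(0,KR/2)$ with probability $1-O(K^{-2})$. Apply Lemma \ref{L:barrier} and \eqref{E:first1} with $KR$ in place of $R$. Since $L=\log R+O(1)$, this gives both upper bounds.

For the lower bounds, let $\eps$ be small and $r=\eps^2R$. Call a particle alive at time $\lfloor\eps R^2\rfloor$ \emph{useful} if its ancestral line has stayed in $B(z_0,R/4)$ and has come within distance $1$ of at most $r^3$ sites. Given $\zeta>R^2$, (F1) shows that the population at that time is at least $\eps^2R^2$ with probability $1-O(\eps)$. Given the tree, each particle is useful with probability $1-O(\eps)$. So, with conditional probability $1-O(\eps)$, there are at least $\eps^2R^2/2$ useful particles.

Apply Proposition \ref{P:lower} at scale $r$ to the subtree of each useful particle. Take for $S$ the sites within distance $1$ of its ancestral line; for BBM this ensures that pioneers of the subtree are pioneers of the whole tree. For $\nu=1$, keep the threshold that defines $\Tc_R(a)$. For $\nu=2$, take $a=4+2\log L/L$ with $L=\log r+t_0$. In both cases $c$ does not depend on $\eps$.

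The unconditional probability that there are this many useful particles and that all of them fail is at most $C(\eps R^2)^{-1}\exp(-c\eps^{-2}/2)$. After division by $\P(\zeta>R^2)$, this tends to $0$ with $\eps$. One success gives $\mu^a_R(\R^4)\ge c(\eps)$ if $\nu=1$, and $\mathsf M_R\ge-C(\eps)$ if $\nu=2$. No particle used has left $B(0,R)$.
\end{proof}

\section{Sharp asymptotics of the conditional first moment}\label{S:sharp}

Let $\rho>2s_{i_2-1}$ be a further constant. Call $x$ a \emph{leader} if $(\ell_x,x)$ is lexicographically largest among the pairs $(\ell_y,y)$ with $y\in\Z^4$ and $|y-x|\le\rho$. For $x\in\Lambda$ set
\[
W_x=\one_{E_x}\quad(\nu=1),\qquad\qquad W_x=\one_{E_x}\one_{\{x\text{ is a leader}\}}\quad(\nu=2).
\]

\begin{proposition}\label{P:sharp}
Fix $J_1$, $J_2$, $\rho$ and $i\ge i_1$. Let $l<i_2$ be an index with $N-l$ fixed and $j:=j_l$ large. There is an $s_l$-periodic function $b_l:\Z^4\to[0,C(J_2)]$ such that, uniformly in $x\in\Lambda$,
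\[
\E[W_x\mid\Fc_i]=q\one_{\Gc_{i_1,i}}M_i\Big(b_l(x)V_i^{-\nu/2}\phi(\xi_i)+O\big((k_i\wedge j)^{-1/1000}H_i\big)\Big).
\]
The implicit constant depends on $J_2$ and $\rho$. The function $b_l$ does not depend on $R$ or $i$, and depends on $a$ only through $a_\infty$.
\end{proposition}

\begin{proof}
Let $W_x^l$ be defined like $W_x$ with $E_x^l$ in place of $E_x$. Define $\Theta$ by $\E[W_x^l\mid\Fc_l]=qM_lV_l^{-\nu/2}\Theta$. Then
\begin{equation}\label{E:Theta}
\E[W_x\mid\Fc_i]=q\one_{\Gc_{i_1,i}}M_i\,\E_\Q[V_l^{-\nu/2}\Theta;\Gc_{i,l}\mid\Fc_i],\qquad V_l^{-\nu/2}\Theta\le C_0H'_l,
\end{equation}
where $C_0=C(J_2)$ comes from \eqref{E:onepoint}. We show that $\Theta$ is close to a fixed function of $\txi_l$, smooth this function, and apply Lemma \ref{L:ballot}(a).

\medskip\noindent\textbf{Step 1: the pioneers are regular.} Write $Z_m(y)=\sum_{z\in\Pi_m}G_y(z)$, and let $\eta>0$. Call $\Pi_l$ \emph{regular} if
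\begin{enumerate}
\item[(i)] $|Z_l(y)-Z_l(x)|\le Le^{-j/3}$ for all sites $y$ with $|y-x|\le\rho$;
\item[(ii)] the empirical measure of $\Pi_l$ is within Prokhorov distance $\eta$ of the harmonic measure of $B_l$.
\end{enumerate}
We claim that, for each $\eta$ and all large $R$,
\begin{equation}\label{E:regular}
\E_\Q[H_l;\Gc_{i,l},\ \Pi_l\text{ is not regular}\mid\Fc_i]\le Cj^{-1/1000}H_i .
\end{equation}

For (i), let $d_m=Z_m(y)-Z_m(x)$, and consider the indices $m<l$ with $L-k_m\le(\log L)^2$. We have $|G_y-G_x|\le Ce^{-j_m}G_x$ on $\Pi_m$. So on the good event, $d_m=o(1)$ at the first such index. Let $\txi_m\in I_m$. Under $\P(\,\cdot\mid\Fc_m)$, the mean of $d_{m+1}-d_m$ is $O(R^{-1})$, since it would vanish without killing. Its variance is at most $CL^2\Delta_me^{-2j_{m+1}}$, by \eqref{E:single}. By Chebyshev's inequality and Lemma \ref{L:rare}, the event $|d_{m+1}-d_m|>Le^{-j_m/2}$ is rare. If none of these events occurs, (i) holds. Apply Proposition \ref{P:super} after the first one that occurs, and then \eqref{E:errors}.

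For (ii), use (F3) to choose $m<l$, with $N-m$ fixed, such that the conditional entrance law into $B_l$ from any boundary point of $B_m$ is within $\eta/2$ of harmonic measure. If $\txi_m\in I_m$, then $\Pi_m$ has order $L^2$ elements. By the law of large numbers, (ii) then fails with $\P(\,\cdot\mid\Fc_m)$-probability $o(1)$. On $\Gc_{m,l}$ we have $M_lH_l\le C(j_m)M_mH_m$. Proposition \ref{P:super} now gives \eqref{E:regular}.

\medskip\noindent\textbf{Step 2: the Gaussian limit at fine scales.} Fix the class of $x$ modulo $s_l$. Consider configurations $\Pi_l$ for which, as $R\to\infty$,
\[
\txi_l\to\xi,\qquad\lambda(Z_l(y)-Z_l(x))\to\mathsf d_y\quad\text{for }|y-x|\le\rho,
\]
with $\txi_l\in I_l$, and for which the empirical measure converges to harmonic measure. Then $|\Pi_l|/L^2$ converges to a limit that does not depend on $\xi$ or $\mathsf d$. By (F2), killing and backtracking have probability $o(1)$ and can be ignored.

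The vector with coordinates
\[
X_m=\lambda(Z_m-n)\quad(l<m\le i_2),\qquad X_y=\lambda(\ell_y-n)\quad(|y-x|\le\rho)
\]
is, up to a constant, $\lambda$ times a sum of independent vectors indexed by $\Pi_l$. Their third moments are bounded, by \eqref{E:single}. So it converges in law to a Gaussian vector, still denoted by $X$. Its covariance does not depend on $\xi$ or $\mathsf d$, and $\mathsf d$ only shifts the differences $X_y-X_x$.

Since $X_m=-2a_\infty j_m-\txi_m\sqrt{2a_\infty j_m}+o(1)$, the conditions in $W_x^l$ become the condition that $X$ lies in a fixed polyhedron $\mathcal E\subset\{X_x\ge0\}$. The forms that define $\mathcal E$ are $X_m$, $X_x$ and $X_y-X_x$, and all have positive variance. The bound on third moments also gives $\log w(z)=\lambda G_x(z)+\frac12\lambda^2\Var_z(\ell_x)+o(\lambda^2)$ on $\Pi_l$. Hence $M_le^{-\lambda n}\to\E e^{X_x}$, and
\[
\Theta\to\Theta_l(\xi,\mathsf d):=(2a_\infty j)^{\nu/2}\,\tilde\E[e^{-X_x};X\in\mathcal E],
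\]
where $\tilde\E$ is the Gaussian law tilted by $e^{X_x}$. The function $\Theta_l$ is continuous.

For $y\ne x$, the branchings in a bounded region where $P(G_y-G_x)\ne0$ already contribute $c(\rho)G_x(z)$ to $\Var_z(\ell_y-\ell_x)$. So $\Var(X_y-X_x)\ge c(\rho)$, and
\[
|\Theta_l(\xi,\mathsf d)-\Theta_l(\xi,0)|\le Cj|\mathsf d| .
\]
By compactness, if $\eta$ is small and $R$ is large, then $|\Theta-\Theta_l(\txi_l,0)|\le Ce^{-j/4}$ for all regular $\Pi_l$ with $\txi_l\in I_l$.

Let $F_0=\Theta_l(\cdot,0)\wedge C_0\phi$ on $I_l$, and $F_0=0$ elsewhere. If $\nu=2$, redefine $F_0$ on the negative axis so that it is odd. Then $|F_0|\le C_0|\phi|$. By the bound in \eqref{E:Theta}, the same configurations satisfy $\Theta=F_0(\txi_l)+O(j^{-1/20}\psi(\xi_l))$. By \eqref{E:errors} and \eqref{E:regular}, we may replace $\Theta$ by $F_0(\txi_l)$ in \eqref{E:Theta}.

\medskip\noindent\textbf{Step 3: smoothing.} Let $\varsigma=j^{-1/100}$, and let $l'$ be the last index with $V_{l'}\ge(1+\varsigma)V_l$. With $\mathcal N$ a standard normal variable, set
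\[
F(V,Y)=V_l^{-\nu/2}\,\E F_0\Big(\frac{Y+\sqrt{V-V_l}\,\mathcal N}{\sqrt{V_l}}\Big),\qquad V>V_l .
\]
We claim that, if $\txi_{l'}\in I_{l'}$, then
\begin{equation}\label{E:smooth}
\E_\Q[V_l^{-\nu/2}F_0(\txi_l);\Gc_{l',l}\mid\Fc_{l'}]=F(V_{l'},Y_{l'})+O(j^{-1/400}K_{l'}).
\end{equation}
Note that $\psi(\xi_{l'})\ge cj^{-2/5}$, so events of probability $O(1/j)$ are negligible. Use Lemma \ref{L:rare}, Doob's inequality and \eqref{E:pmom} with $p=400$. Outside such an event there is no backtracking, and $|Y_m-Y_{l'}|\le\varsigma^{1/4}\sqrt{V_l}$ for $l'\le m\le l$. If $\Gc_{l',l}$ nevertheless fails, then either $|\txi_l|\ge j^{1/10}/2$, or $\nu=2$ and $|\txi_l|\le4\varsigma^{1/4}$. In both cases $|F_0(\txi_l)|\le Cj^{-1/400}\psi(\xi_{l'})$. So we may drop $\Gc_{l',l}$ from \eqref{E:smooth}.

Given $\Fc_{l'}$, the variable $\tilde A_l$ is a sum of order $L^2$ independent terms. Each is within a factor $1+O(j^{1/10}/L)$ of the corresponding term of $A_l$. By Lemma \ref{L:moments} and the central limit theorem, $\txi_l$ is asymptotically Gaussian under $\Q$. Its mean is $Y_{l'}/\sqrt{V_l}+O(j^{-2/5})$ and its variance is $(V_{l'}/V_l-1)(1+O(j^{-1/2}))$. Removing the two error terms changes the Gaussian law by $O(j^{-1/3})$ in total variation. This proves \eqref{E:smooth} when $|\xi_{l'}|\le j^{1/20}$. For larger $|\xi_{l'}|$, both Gaussian integrals of $F_0$ are smaller than any power of $j$.

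\medskip\noindent\textbf{Step 4: conclusion.} The function $F$ solves the heat equation. We have $|F|\le C_0V^{-\nu/2}|\phi(\xi)|$, by positivity of the heat semigroup (killed at $0$ if $\nu=2$). Write $F(V,\cdot)$ as a Gaussian convolution of $F(V',\cdot)$, with $V'=V_l\vee(V/2)$. This shows that \eqref{E:class} holds for $V\ge2V_l$, and holds with an extra factor $\varsigma^{-3}\le j^{1/20}$ for $V_{l'}\le V\le2V_l$. So Lemma \ref{L:ballot}(a) applies on $[i,l']$.

Together with \eqref{E:smooth} and \eqref{E:errors}, it shows that the expectation in \eqref{E:Theta} equals $F(V_i,Y_i)$ up to the stated error. Finally $V_l/V_i\to0$, and expanding the Gaussian kernel gives
\[
F(V_i,Y_i)=b_l(x)V_i^{-\nu/2}\phi(\xi_i)+o(1),\qquad b_l(x)=\frac1{\sqrt{2\pi}}\int_\R\xi^{\nu-1}F_0(\xi)\,d\xi .\qedhere
\]
\end{proof}

\section{Convergence (proof of Theorems \ref{T:max} and \ref{T:measure})}\label{S:conv}

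Fix $\beta>0$. Let $\mathcal S=\{\zeta>\beta R^2\}$ and $\P^*=\P_0(\,\cdot\mid\mathcal S)$. By (F1), $\P^*\le C(\beta)\bP$.

\subsection{A macroscopic approximation}

For a fixed index $i$ and a continuous function $g$, define
\begin{equation}\label{E:Phi}
\begin{gathered}
\Phi_i(x)=\exp\Big(\sum_{z\in\Pi_i(x)}\frac{\kappa G_x(z)}{t(z)+\log t(z)}\Big)V_i^{-\nu/2}\big(\phi(\txi_i)-k_i^{-1/20}\big)_+,\\
\Xi_i(g)=R^{-4}\sum_xg(x/R)\Phi_i(x).
\end{gathered}
\end{equation}
The last sum is over the sites of $B(0,R)$ with $\dist(0,B_i(x))\ge s_i$.

\begin{lemma}\label{L:macro}
Under $\P^*$, the variable $\Xi_i(g)$ converges in law as $R\to\infty$. The limit depends on $a$ only through $a_\infty$.
\end{lemma}

\begin{proof}
Finitely many cubes $B_i(x)$ are involved, and they converge after rescaling by $R$. Consider the associated exit measures $R^{-2}\sum_{z\in\Pi_i(x)}\delta_{z/R}$. Up to $o(1)$, the variable $\Xi_i(g)$ is a fixed continuous function of these measures. So it suffices to show that they converge jointly in law.

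Let $X_0$ be $R^{-2}$ times the population just after time $\beta R^2$, killed particles included, so that $\mathcal S=\{X_0>0\}$. Let each of $X_1,\dots,X_p$ be either $X_0$ or the integral of a bounded continuous function against one of the exit measures. Then $\bE[X_1\cdots X_p]$ is a sum over the possible genealogies of $p$ marked particles.

The binary genealogies with $p$ distinct leaves have $p-1$ free branching times. Their contributions are Riemann sums, which converge by Donsker's theorem; the exit time of $D$ provides the domination. The other genealogies have fewer free times and contribute $O(R^{-2})$. So all these moments converge.

Each of these variables also satisfies $\bE[e^{\eps|X|}-1]\le C$ for some $\eps>0$. For the exit measures, this is because $\eps R^{-2}(6-|z|^2/R^2)$ is a supersolution of \eqref{E:pde} for small $\eps$. For $X_0$, run $u\mapsto u+\Psi(u)$, or $u'=\Psi(u)$, for time $\beta R^2$ from $\eps R^{-2}$. By the method of moments, the variables converge jointly in law under the probability measure $X_0\,d\bP$. By (F1), $\limsup_R\bP(0<X_0\le\eps)\le C\eps$. So we may divide the density by $X_0$, which gives convergence under $\P^*$.
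\end{proof}

\begin{lemma}\label{L:approx}
Let $\eps>0$ and $|g|\le1$. There are $J_1$ and $J_2$ with the following property. For every $\rho$ there is a constant $\bar b\ge0$ such that, for all large fixed $i$ and then all large $R$, outside an event of $\bP$-measure $\eps$:
\begin{enumerate}
\item[(a)] at most $\eps qR^4$ sites $x\in\Tc$ lie outside $\Lambda$ or fail $E_x$;
\item[(b)] $\big|(qR^4)^{-1}\sum_{x\in\Lambda}g(x/R)\,\E[W_x\mid\Fc_i(x)]-\bar b\,\Xi_i(g)\big|\le\eps$.
\end{enumerate}
\end{lemma}

\begin{proof}
Choose $J$ by Lemma \ref{L:barrier}, and then $J_2$ by \eqref{E:first2}. This gives (a) for any $J_1\ge J_2$.

Where $\Phi_i\ne0$ or $\txi_i\in I_i$, the exponential in \eqref{E:Phi} is $M_i(1+O(k_i^{-1/2}))$, by \eqref{E:uh}. Hence $\Phi_i\le CM_iH_i'\one_{\{\Pi_i\ne\emptyset\}}$, and
\[
\Phi_i=M_i\big(V_i^{-\nu/2}\phi(\xi_i)+O(k_i^{-1/40}K_i)\big)\qquad\text{on }\Gc_{i_1,i}.
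\]
Also $\bE[M_iH_i;\Gc_{i_1,i}]\le C(J_1)$ for $x\in\Lambda$, by Proposition \ref{P:super} and \eqref{E:start}. By Proposition \ref{P:sharp}, the normalised sum in (b) is within $C(J_1,J_2,\rho)(k_i\wedge j_l)^{-1/1000}$, in $L^1(\bP)$, of
\[
R^{-4}\sum_{x\in\Lambda}g(x/R)\,b_l(x)\one_{\Gc_{i_1,i}}\Phi_i(x).
\]
Let $\Lambda'$ be the $s_l$-periodic set defined by the conditions \eqref{E:cantor} with $m\ge l$. Drop the indicator, and sum over those sites of $\Lambda'$ that appear in \eqref{E:Phi} instead of over $\Lambda$. On $\Oc_J$, this costs at most $C(J,J_2)(J_1\wedge j_l)^{-1/1000}$ in $L^1(\bP)$, by Lemma \ref{L:ballot}(b), Proposition \ref{P:super} and \eqref{E:omega}. We choose $J_1$ large and then, given $\rho$, we choose $j_l$ large.

On each cube of generation $i$, the function $\Phi_i$ is, up to $o(1)$, a bounded Lipschitz function of $x/R$, with constants depending only on $i$. It vanishes outside an event of bounded $\bP$-measure. So we may replace the periodic function $b_l\one_{\Lambda'}$ by its mean $\bar b$, at a cost $o(1)$.
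\end{proof}

\subsection{Decoupling}

Fix $i\ge i_1+5$. For $x\in\Lambda$, let $\Cc_x$ be the event that the descendants of $\Pi_i(x)$ stay in $B_{i-4}(x)$. Then $W_x\le\one_{\Cc_x}$ by \eqref{E:confined}. When $\txi_i\in I_i$, \eqref{E:leave} gives $\P(\Cc_x\mid\Fc_i(x))\ge1-e^{-6\Delta_i}$. Define
\[
p_x=\one_{\Cc_x}\frac{\E[W_x\mid\Fc_i(x)]}{\P(\Cc_x\mid\Fc_i(x))}.
\]
Then
\begin{equation}\label{E:px}
\bE\big|p_x-\E[W_x\mid\Fc_i(x)]\big|\le Ce^{-6\Delta_i}q .
\end{equation}
Say that a bounded random variable $X$ \emph{ignores} $x$ if it agrees on $\Cc_x$ with an $\Fc_i(x)$-measurable variable. In that case
\begin{equation}\label{E:orth}
\bE[(W_x-p_x)X]=0 .
\end{equation}
Write $x\sim y$ if $Q_{i-5}(x)=Q_{i-5}(y)$.

\begin{lemma}\label{L:decouple}
If $x,y\in\Lambda$ and $x\not\sim y$, then $W_y$ and $p_y$ ignore $x$. Moreover, for fixed $J_1$ and $J_2$,
\begin{equation}\label{E:near}
\limsup_{R\to\infty}\,(qR^4)^{-2}\sum_{x\sim y,\ x\ne y}\bE[(W_x+p_x)(W_y+p_y)]\longrightarrow0\qquad\text{as }i,\rho\to\infty .
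\end{equation}
\end{lemma}

\begin{proof}
By \eqref{E:cantor}, $B_{i-4}(x)$ lies in the interior of $Q_m(x)$ for every $m\le i-5$. Since $B_m(y)$ is a union of cubes of generation $m$, the set $B_{i-4}(x)$ is inside $B_m(y)$ or disjoint from it. For $m\ge i-4$ the two sets are disjoint.

So, on $\Cc_x$, no descendant of $\Pi_i(x)$ crosses the boundary of any $B_m(y)$ or visits $B_{i-4}(y)$. Removing these descendants changes neither the pioneers $\Pi_m(y)$, nor the backtracking and confinement events of $y$, nor the thickness of any site in $B_i(y)$. This proves the first claim.

By \eqref{E:onepoint} and \eqref{E:Mbound}, $p_y\le Cqk_i^2e^{4k_i}\epsilon_i$. So $\sum_{y\sim x}p_y\le CqR^4\epsilon_i$. Since $\bE p_x=\bE W_x\le Cq$, the terms of \eqref{E:near} that involve some $p$ contribute $O(\epsilon_i)$.

For the terms $W_xW_y$, sum Proposition \ref{P:two} over $m>i-5$. If $\nu=1$, this gives $O(\epsilon_i)$, and the pairs in a common cube of generation $i_2-1$ contribute $O(1/(qR^4))=o(1)$. If $\nu=2$, two leaders are more than $\rho$ apart, so only the indices $m<i_2$ with $s_{m-1}\ge\rho/2$ occur. The sum of $\epsilon_m$ over these tends to $0$.
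\end{proof}

\subsection{Proof of the main theorems}

Let $R_0$ denote the scale called $R$ in the theorems, and take $R=R_0/\sqrt\beta$. By (F1) and (F2), under $\P^*$ the process stays in $B(0,R/2)$ with probability $1-O(\beta)$. On this event killing has no effect and all thick sites belong to $\Tc$. We choose $\beta$ small before all the other parameters.

\begin{proof}[Proof of Theorem \ref{T:measure}]
Take $\nu=1$ and $\kappa n=a_\infty(\log R_0)^2$. The formula for $\lambda$ gives
\[
qR^4\sim c(\beta)R_0^{4-a_\infty}(\log R_0)^{a_\infty-1}.
\]
Let $g$ be continuous with $|g|\le1$. Expand the second moment of
\[
(qR^4)^{-1}\sum_{x\in\Lambda}g(x/R)(W_x-p_x).
\]
The pairs $x\not\sim y$ contribute nothing, by \eqref{E:orth}. The diagonal contributes $O(1/(qR^4))$. The remaining pairs are covered by \eqref{E:near}. So this variable is small in $L^2(\bP)$ when $i$ is large.

By \eqref{E:px} and Lemma \ref{L:approx}, the variable $(qR^4)^{-1}\sum_{x\in\Tc}g(x/R)$ can therefore be approximated in $\P^*$-probability, as closely as we wish, by variables $\bar b\,\Xi_i(g)$. These converge in law by Lemma \ref{L:macro}. Since $\beta$ is arbitrary, the laws of $\int g\,d\mu^{a_\infty}_{R_0}$ are Cauchy for the Prokhorov distance, for every bounded continuous $g$.

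The total masses and the supports of these measures are tight. So the measures converge in law. The limit is nonzero almost surely by Theorem \ref{T:tight}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{T:max}]
Take $\nu=2$ and $\kappa n=(4\log R_0+2\log\log R_0+\alpha)\log R_0$. Then $qR^4\to c(\beta)e^{-\alpha}$. For small $\eps$, Lemma \ref{L:approx}(a) says that every thick site lies in $\Lambda$ and satisfies $E_x$. If there is a thick site, then some thickest site is a leader. So, outside an event of $\P^*$-probability $O(\beta)+C(\beta)\eps$,
\begin{equation}\label{E:product}
\one_{\{\mathsf M_{R_0}<\alpha\}}=\prod_{x\in\Lambda}(1-W_x).
\end{equation}
Order the sites of $\Lambda$. Note that $\max_xp_x=o(1)$. Telescoping gives
\begin{multline}\label{E:telescope}
\bE\Big[\one_{\mathcal S}\prod_x(1-p_x)\Big]-\bE\Big[\one_{\mathcal S}\prod_x(1-W_x)\Big]\\
=\sum_x\bE\Big[(W_x-p_x)\one_{\mathcal S}\prod_{y<x}(1-p_y)\prod_{y>x}(1-W_y)\Big].
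\end{multline}
In the term of index $x$, delete the factors with $y\sim x$. The total cost is at most the sum in \eqref{E:near}. Next, replace $\mathcal S$ by the same event for the tree with the strict descendants of $\Pi_i(x)$ removed. After these two changes every term vanishes, by \eqref{E:orth} and Lemma \ref{L:decouple}.

We bound the cost of the second change. On $\Cc_x$, it matters only on the event $\mathcal S'$ that $\mathcal S$ holds and the progeny of every particle alive just after time $\beta R^2$ has diameter at most $10s_{i-4}$. Let $\eta>0$. By (F1),
\[
\limsup_R\bP\big(\beta R^2<\zeta\le(\beta+\eta)R^2\big)\le C\eta .
\]
If $\zeta$ is larger, then on $\mathcal S'$ a line of descent of duration about $\eta R^2$ has diameter at most $10s_{i-4}$. This line can be chosen using only the tree, so the probability tends to $0$ as $R\to\infty$ and then $i\to\infty$. Hence $\limsup_R\bP(\mathcal S')\to0$ as $i\to\infty$.

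By Proposition \ref{P:two}, $\sum_xW_x$ is bounded in $L^2(\bP)$, uniformly in $i$ and $\rho$. So is $\sum_x(W_x-p_x)$, by \eqref{E:orth} and \eqref{E:near}. The cost of the second change is therefore at most $C\bP(\mathcal S')^{1/2}$. Thus \eqref{E:telescope} is small when $\rho$ and $i$ are large.

Since $\max_xp_x=o(1)$, we may replace $\prod_x(1-p_x)$ by $\exp(-\sum_xp_x)$. Now use \eqref{E:product}, \eqref{E:px}, and Lemmas \ref{L:approx} and \ref{L:macro} with $g=1$. The parameters can be chosen for finitely many values of $\alpha$ at once. Neither $\bar b$ nor the limit law of $\Xi_i(1)$ depends on $\alpha$. So, for each $\eps>0$ and each finite set of values of $\alpha$, there is a variable $\mathcal Z_\eps\ge0$ such that, for these values,
\[
\limsup_{R_0\to\infty}\Big|\P_0(\mathsf M_{R_0}<\alpha\mid\zeta>R_0^2)-\E\big[\exp(-e^{-\alpha}\mathcal Z_\eps)\big]\Big|\le\eps .
\]
Let $\eps\to0$ while the finite set increases to the rationals. Along a subsequence, $\mathcal Z_\eps$ converges in law in $[0,\infty]$ to some $\mathcal Z$. The probabilities then converge to $\E[\exp(-e^{-\alpha}\mathcal Z)]$ for rational $\alpha$. By monotonicity and continuity of the limit, they converge for all $\alpha$, with either strict or weak inequality. By Theorem \ref{T:tight}, $\mathcal Z$ has no atom at $0$ or at $\infty$.
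\end{proof}

\end{document}
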